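\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\sm}{T^1\Sigma}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Singular orbits are closed]{Singular orbits on surfaces with nonpositive magnetic curvature are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Magnetic flows, flat geodesics, ergodicity, equilibrium states}
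\subjclass{37D40, 37D25, 37D35, 53C22}
\begin{abstract}
On a smooth closed surface whose magnetic curvature is nonpositive and not identically zero, every orbit along which this curvature vanishes is closed, and these orbits form finitely many isolated circles and flat annuli. For the zero field, this solves Katok's problem on flat geodesics for smooth metrics. We deduce ergodicity of the Liouville measure, the Bernoulli property for constant fields, uniqueness of the measure of maximal entropy, and a description of the equilibrium states of H\"older potentials.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A charged particle on a surface moves along a curve whose geodesic curvature is prescribed by the magnetic field. If the magnetic curvature is negative, the resulting flow is Anosov. If it is only nonpositive, hyperbolicity is lost along the \emph{singular} orbits, on which the magnetic curvature vanishes for all time. Hasselblatt and Wang \cite{HW} studied this case for constant fields. Among other things, they obtained a flat strip theorem, topological transitivity and existence of equilibrium states. Their results leave open how large and how complicated the singular set can be. We determine this set, for fields that need not be constant.

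\subsection{Main results}
Let $\Sigma$ be a closed connected oriented surface with a $C^\infty$ metric of Gaussian curvature $K$, and let $i$ denote rotation by $\pi/2$. For $b\in C^\infty(\Sigma)$, the \emph{magnetic flow} $f_t\colon\sm\to\sm$ is defined by $D\dot\gamma/dt=b(\gamma)\,i\dot\gamma$. Its \emph{magnetic curvature} at $v\in T^1_p\Sigma$ is
\[K_b(v)=K(p)+b(p)^2-db(iv).\]

\begin{definition}[Hyperbolic magnetic flow; singular set]
The magnetic flow is \emph{hyperbolic} if
\begin{equation}\tag{H}\label{H}
K_b\le0\quad\text{and}\quad K_b\not\equiv0.
\end{equation}
We put $\Sing=\{v\in\sm\mid K_b(f_tv)=0\text{ for all }t\in\R\}$ and $\Reg=\sm\smallsetminus\Sing$.
\end{definition}

Hypothesis (H2) of \cite{HW} is the case of \eqref{H} in which $b$ is constant and $K<0$. We assume \eqref{H} throughout and prove the following.
\begin{description}
\item[Singular set (Theorem \ref{thm:main})] Every singular orbit is closed. The set $\Sing$ is a disjoint union of finitely many closed orbits and finitely many compact annuli of parallel closed orbits.
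\item[Flat strips and flat geodesics (Corollary \ref{cor:main})] Magnetic flat strips are periodic, and the flow is Anosov if and only if all its closed orbits are hyperbolic. On a smooth closed nonpositively curved surface of negative Euler characteristic, all geodesics contained in $\{K=0\}$ are closed, and the prime ones lie in finitely many free homotopy classes.
\item[Ergodicity and mixing (Theorems \ref{thm:erg} and \ref{thm:mix})] The Liouville measure is ergodic and has positive entropy. It is Bernoulli if $b$ is constant or has no zeros. In particular, flows satisfying (H2) of \cite{HW} are topologically mixing.
\item[Equilibrium states (Theorem \ref{thm:es})] A H\"older potential has at most one ergodic equilibrium state that is not carried by a singular closed orbit. The measure of maximal entropy is unique.
\item[Nonuniqueness (Proposition \ref{prop:non})] If $b$ is a nonzero constant and there is a flat strip, then some smooth Bowen-bounded potential has uncountably many ergodic equilibrium states. So the uniqueness question of \cite[\S2]{HW} has a negative answer for general Bowen-bounded potentials.
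\end{description}
The horocycle flow shows that Theorem \ref{thm:main} needs $K_b\not\equiv0$. Some smoothness is needed as well, since Qiu \cite{Qiu} constructed a nonclosed flat geodesic for a $C^{3,1/3}$ metric. We do not determine the optimal regularity. If $b$ has zeros but $b\not\equiv0$, we obtain the Bernoulli property only up to a possible rotation factor.

\subsection{Organization of this article}
Section \ref{sec:back} describes the orbits near a given one in Fermi coordinates and states the results from smooth ergodic theory that we use.

Section \ref{sec:sing} proves Theorem \ref{thm:main}. It starts from the fact that moving a vector sideways takes it away from $\Sing$ within a bounded distance (Lemma \ref{lem:escape}). We use this twice. First, a singular orbit that quickly returns very close to itself, without closing up, spirals sideways; so close returns take a long time (Proposition \ref{prop:return}). It follows that an invariant measure on an aperiodic minimal set gives little mass to nearly parallel pairs of vectors. Second, once such pairs are negligible, an identity for pairs of crossing orbits shows that a smoothing of the measure varies slowly in the sideways direction. This again contradicts Lemma \ref{lem:escape}.

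Section \ref{sec:erg} uses that $\Reg$ is now known to be connected and of full measure. Section \ref{sec:ex} gives the example of nonuniqueness.

\subsection{Some prior works on singular orbits}
For $b=0$, Theorem \ref{thm:main} is \cite[Conjecture 1.2]{Wu}. The problem is attributed to Katok in \cite{RRW}, where it is recorded as open for smooth metrics. F.~Rodriguez Hertz \cite{RH} and Cao and Xavier \cite{CX} proved that Riemannian flat strips are periodic. Wu \cite{Wu} proved the conjecture when $\{K<0\}$ has finitely many components, and showed that finiteness follows from closedness. That a nonclosed flat geodesic cannot be asymptotic to a closed one follows from Ruggiero's theorem on areas of ideal triangles \cite{Rug}. Proposition \ref{prop:return} is a quantitative relative of that area argument which requires no closed orbit.

Recently, F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW} proved for $b=0$ that $\Sing$ has zero Liouville measure, so that the geodesic flow is Bernoulli. This is the closest earlier result, and it needs only a $C^{3,1}$ metric. They also announce, with Pesin, that for smooth metrics the invariant measures on $\Sing$ have angular conditionals of dimension zero. Their proof uses angular Fourier modes, as do those of Lefeuvre \cite{Lef} and, for billiards, of \cite{OAI}. We share with \cite{RRW} the strategy of smoothing an invariant object and showing that a horizontal derivative is small, with errors controlled by the vanishing of curvature. Infinite-order vanishing of curvature is used in \cite{LiuLiu}. Lemma \ref{lem:identity} is an approximate form of the bi-invariance of matrix coefficients that underlies the Mautner phenomenon \cite{Moore}.

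For geodesic flows, uniqueness of the measure of maximal entropy is due to Knieper \cite{Kni}, and uniqueness of equilibrium states under a pressure gap is due to Burns, Climenhaga, Fisher and Thompson \cite{BCFT}. We follow the approach of Lima and Poletti \cite{LP} through homoclinic classes. A magnetic counterpart of \cite{BCFT} by Coles, Hasselblatt and Wu is cited in \cite{HW} as in preparation, and it may overlap with Theorem \ref{thm:es}. The shear used in Theorem \ref{thm:mix} and Proposition \ref{prop:non} is emphasized in \cite{HW}.

\section{Background}\label{sec:back}
The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Magnetic flows}
Let $\pi\colon\sm\to\Sigma$ be the projection, by which we regard functions on $\Sigma$ as functions on $\sm$. Let $X$ generate the geodesic flow, let $V$ generate the rotations $R_\theta$ of the fibers, and let $H=[V,X]$. The flow $\psi_y$ of $H$ parallel transports $v$ along the geodesic tangent to $iv$. We have $[V,H]=-X$ and $[X,H]=KV$. Distances and volume on $\sm$ are those for which $X,H,V$ are orthonormal. All three fields preserve this volume, whose normalization is the Liouville measure.

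The magnetic flow is generated by $F=X+bV$ and preserves volume. Moreover, $K_b=K+b^2-Hb$ and
\begin{equation}\label{eq:bracket}
[F,H]=-bF+K_bV.
\end{equation}
The $H$-component of a vector transported by $df_t$ solves the Jacobi equation $\ddot y+K_by=0$. Averaging \eqref{H} over $\sm$ shows that $\Sigma$ has genus at least $2$.

A singular vector maximizes $K_b$ on its fiber. Since $VK_b=Xb$ and $V^2K_b=Hb$,
\begin{equation}\label{eq:b}
Fb=Xb=0\quad\text{and}\quad Hb\le0\qquad\text{on }\Sing.
\end{equation}

\subsection{Fermi coordinates}
Fix a small $\eta>0$. For every $v\in\sm$, the map $(t,y)\mapsto\pi\psi_yf_tv$ is a local diffeomorphism on $\R\times[-\eta,\eta]$ and is injective on $[-\eta,\eta]^2$. It pulls the metric back to $G^2dt^2+dy^2$, where $G(t,0)=1$. The curves $y=\mathrm{const}$ have unit tangent $W_v=\psi_yf_tv$ and geodesic curvature $\kappa=-\partial_yG/G$, and
\begin{equation}\label{eq:W}
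\kappa(t,0)=b(f_tv),\qquad\partial_y\kappa=K+\kappa^2,\qquad\nabla_\xi W_v=\kappa\langle\xi,W_v\rangle\,iW_v.
\end{equation}
We call $(t,y,\theta)\mapsto R_\theta\psi_yf_tv$ the \emph{chart of $v$}. In this chart the volume is $G\,dt\,dy\,d\theta$, we have $V=\partial_\theta$, and
\begin{equation}\label{eq:XH}
X=\frac{\cos\theta}G\partial_t+\sin\theta\,\partial_y-\kappa\cos\theta\,\partial_\theta,\qquad
H=-\frac{\sin\theta}G\partial_t+\cos\theta\,\partial_y+\kappa\sin\theta\,\partial_\theta.
\end{equation}
The function $\Delta=b-\kappa$ satisfies $\partial_y\Delta=-K_b(\psi_yf_tv)+(b+\kappa)\Delta$ and $\Delta(t,0)=0$, so
\begin{equation}\label{eq:Delta}
\Delta(t,y)=-\int_0^yK_b(\psi_zf_tv)\exp\Big(\int_z^y(b+\kappa)\Big)\,dz.
\end{equation}
Thus $y\Delta\ge0$ and $|\Delta|\le C|y|$. Since $dK_b=0$ wherever $K_b=0$,
\begin{equation}\label{eq:cubic}
|\Delta|\le C|y|^3\qquad\text{if }v\in\Sing.
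\end{equation}

\subsection{Nearby orbits}
Write an orbit near that of $v$ as $f_{s(t)}v'=R_{\theta(t)}\psi_{y(t)}f_tv$. By \eqref{eq:XH},
\begin{equation}\label{eq:ode}
\dot y=G\tan\theta,\qquad\dot\theta=\frac G{\cos\theta}\big(\Delta+\kappa(1-\cos\theta)\big),\qquad\dot s=\frac G{\cos\theta}.
\end{equation}
By a \emph{solution along $v$} we always mean a solution $(y,\theta)$ that stays in the box $|y|,|\theta|\le\eta$. For small $\eta$, every solution satisfies $\frac12\le\dot s\le2$ and a linear system
\begin{equation}\label{eq:lin}
\dot y=\alpha\theta,\quad\dot\theta=ky+D\theta,\qquad\text{with }\tfrac12\le\alpha(t)\le2,\quad0\le k(t)\le C,\quad|D(t)|\le C|\theta(t)|.
\end{equation}

\begin{lemma}\label{lem:cone}
Let $\eta$ be small, and let a solution have $y\theta\ge0$ at $t_0$. Then for $t\ge t_0$ it stays in one closed quadrant, $|y|$ is nondecreasing, and $|\theta(t)|\ge|\theta(t_0)|/2$. If $|\Delta|\le C_n|y|^{2n-1}$ for some $n\ge1$, then also
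\begin{equation}\label{eq:theta}
|\theta(t)|\le C_n'\big(|\theta(t_0)|+|y(t)|^n\big),
\end{equation}
where $C_n'$ depends only on $C_n$. The same holds in backward time if $y\theta\le0$ at $t_0$.
\end{lemma}
\begin{proof}
The form of \eqref{eq:lin} is preserved by $(y,\theta)\mapsto(-y,-\theta)$ and by $(t,\theta)\mapsto(-t,-\theta)$, so assume $y,\theta\ge0$ at $t_0$. This quadrant is forward invariant because $\alpha,k\ge0$. In it, $\int|D|\,dt\le C\int\dot y\,dt\le C\eta\le\log2$. Now apply Gronwall's inequality to $\dot\theta\ge-|D|\theta$ and to $\frac d{dt}\theta^2\le C\Delta\dot y+2|D|\theta^2$.
\end{proof}

\begin{corollary}\label{cor:cone}
Let $(y,\theta)$ be a nonzero solution along $v$.
\begin{enumerate}
\item Its domain splits into at most two intervals, on each of which neither $y$ nor $\theta$ changes sign. On the first $|y|$ is nonincreasing, and on the second it is nondecreasing. Moreover, $y$ has at most one zero.
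\item If the domain is unbounded above (resp.\ below), then $y$ has no zero and $y\theta\le0$ (resp.\ $y\theta\ge0$).
\item If the domain is $\R$, then $(y,\theta)\equiv(y_0,0)$. For each $z$ in the closed interval between $0$ and $y_0$ we have $\Delta(\cdot,z)\equiv0$, and $t\mapsto\psi_zf_tv$ parametrizes a singular orbit.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), split at the first time when $y\theta\ge0$. If $y\theta\ge0$ and $\theta\ne0$ at some time, then $|y|$ grows at least linearly from then on. This gives the rest of (1), and (2). In (3), part (2) gives $y\equiv y_0\neq0$ and $\theta\equiv0$, so $\Delta(\cdot,y_0)\equiv0$. By \eqref{eq:Delta} and \eqref{H}, $K_b(\psi_zf_tv)=0$ and $\Delta(t,z)=0$ for all $t$ and all $z$ between $0$ and $y_0$.
\end{proof}

\subsection{Dynamics preliminaries}
The following facts about $C^\infty$ flows without fixed points on closed $3$-manifolds are not needed in Section \ref{sec:sing}. An invariant probability measure is \emph{hyperbolic} if almost every point has a positive and a negative Lyapunov exponent.
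\begin{enumerate}
\item[(D1)] For a hyperbolic measure, almost every $x$ has a local strong stable manifold. This is a $C^1$ arc through $x$, transverse to the flow, whose tangent vectors are contracted exponentially. The orbits through these arcs for all $f_tx$ form an immersed surface $W^s(x)$. Likewise one defines $W^u(x)$ \cite{Pes,BP}.
\item[(D2)] (Absolute continuity \cite{Pes,BP}.) Let the volume be invariant and hyperbolic, and let $Z$ be an invariant null set. Then for almost every $x'$, almost every $x$ is such that no transverse intersection point of $W^s(x)$ and $W^u(x')$ lies in $Z$.
\item[(D3)] An ergodic hyperbolic invariant volume has positive entropy. The flow is then isomorphic to a Bernoulli flow or to the product of one with a rotation; for geodesic flows only the first case occurs \cite{Pes,LLS}.
\item[(D4)] Ergodic hyperbolic measures $m,m'$ are \emph{homoclinically related} if for $m$-almost every $x$ and $m'$-almost every $x'$, there are transverse intersections of $W^s(x)$ with $W^u(x')$ and of $W^u(x)$ with $W^s(x')$. This is an equivalence relation \cite[Proposition 10.1]{BCL}. Each class contains at most one equilibrium state of a given H\"older potential. This follows from \cite[Theorem 1.1]{BCL} and \cite{BS}, and it is stated in this form in \cite[Theorem B]{LiLiu}.
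\item[(D5)] Every continuous potential has an equilibrium state \cite{New}.
\end{enumerate}

\section{The singular set}\label{sec:sing}
\subsection{Transverse escape}
\begin{lemma}\label{lem:escape}
There are $L,\eps_0>0$ such that for every $u\in\sm$, some $\psi_yu$ with $0\le y\le L$ has distance greater than $\eps_0$ from $\Sing$.
\end{lemma}
\begin{proof}
Otherwise compactness gives a $v$ with $\psi_yv\in\Sing$ for all $y\in\R$. Let $S(t,y)=f_t\psi_yv$. By \eqref{eq:bracket}, along a singular orbit we have $df_t(H)=H+xF$ with $\dot x=b$ and $x(0)=0$. So $dS(\partial_y-x\partial_t)=H$. Since $|x|\le C|t|$, the field $\partial_y-x\partial_t$ is complete. Hence $S(\R^2)\subset\Sing$ is invariant under both $f_t$ and $\psi_y$.

On this set, \eqref{eq:bracket} gives $d\psi_y(F)=GF$ with $\partial_yG=-bG$, for all $y\in\R$. So $\Phi(t,y)=\pi\psi_yf_tv$ pulls the metric back to $G^2dt^2+dy^2$ with $G\ge e^{-C|y|}$. This metric is complete, so $\Phi$ is a covering of $\Sigma$. Each of the half-planes $\pm y\ge0$ contains arbitrarily large balls and therefore maps onto $\Sigma$. By \eqref{eq:b}, $b\circ\Phi$ is independent of $t$ and nonincreasing in $y$. Hence $\max b\le b(v)\le\min b$, and $b$ is constant. Now $K_b=K+b^2$ is a function on $\Sigma$ that vanishes on $\Phi(\R^2)=\Sigma$, contrary to \eqref{H}.
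\end{proof}

\subsection{Return times}
\begin{proposition}[Close returns are slow]\label{prop:return}
There is an $\eta_1>0$ with the following property. Let $v\in\Sing$ and $n\ge1$, and suppose $|\Delta|\le C_n|y|^{2n-1}$ in the chart of $v$. If
\[f_\tau v=R_{\theta_0}\psi_{y_0}v,\qquad|y_0|,|\theta_0|<\eta_1,\qquad(y_0,\theta_0)\ne(0,0),\]
then, with $c_n>0$ depending only on $C_n$,
\[|\tau|\ge c_n\int_{|y_0|}^{\eta_1}\frac{y\,dy}{|\theta_0|+y^n}.\]
\end{proposition}
\begin{proof}
We treat $y_0,\theta_0\ge0$. The other cases differ only in signs and in the direction of time. The constants $C$ below do not depend on $\eta_1$. Follow the solution with initial values $(y_0,\theta_0)$ and $s(0)=\tau$, so that
\begin{equation}\label{eq:self}
f_{s(t)}v=R_{\theta(t)}\psi_{y(t)}f_tv.
\end{equation}
As long as $y\le\eta_1$, \eqref{eq:theta} with exponent $1$ gives $0\le\theta\le C\eta_1<\eta$, so the solution can be continued. Let $I=[0,T]$ be an interval on which $y\le\eta_1$. We claim that
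\begin{equation}\label{eq:area}
\int_Iy\,dt\le C|\tau|.
\end{equation}

Since $(y,\theta)\ne(0,0)$, \eqref{eq:self} and injectivity of the chart of $f_tv$ imply $|s(t)-t|\ge\eta$. In particular, $s(t)-t$ has the sign of $\tau$ on $I$. Call $t_0,\dots,t_l\in I$ a \emph{chain} if $t_{j+1}=s(t_j)$ for all $j<l$. The points of a chain are $\eta$-separated. For all but the largest of them, Lemma \ref{lem:cone} gives $\theta(t_j)\le\frac2\eta\int_{t_j}^{t_j+\eta}\theta\,dt$. Since $\int_I\theta\,dt\le2\int_I\dot y\,dt\le2\eta_1$, every chain satisfies
\begin{equation}\label{eq:sum1}
\sum_j\theta(t_j)\le C\eta_1.
\end{equation}
Put $v_j=f_{t_j}v\in\Sing$ and $Y_j=y(t_0)+\dots+y(t_{j-1})$. By \eqref{eq:self}, $d(v_{j+1},\psi_{y(t_j)}v_j)\le\theta(t_j)$. The maps $\psi_Y$ with $0\le Y\le L$ are uniformly Lipschitz, so telescoping and \eqref{eq:sum1} give $d(v_j,\psi_{Y_j}v_0)\le C\eta_1$ whenever $Y_j\le L$. If $Y_{l+1}>L$, then every $\psi_Yv_0$ with $0\le Y\le L$ lies within $(C+1)\eta_1$ of $\Sing$. For small $\eta_1$ this contradicts Lemma \ref{lem:escape}. Hence every chain satisfies
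\begin{equation}\label{eq:sum2}
\sum_jy(t_j)\le L.
\end{equation}

Let $\tilde s$ be $s$ if $\tau>0$ and $s^{-1}$ if $\tau<0$, regarded as a partially defined map of $I$ to itself. It moves points to the right by at least $\eta$. Each $t\in I$ with $t>2|\tau|$ is in its range: if $\tau>0$ then $s(0)<t<s(t)$, and if $\tau<0$ then $0<\tau+t/2\le s(t)<t$. So the iterates of $I_0=I\cap[0,2|\tau|]$ cover $I$. Since $|\log\dot s|\le C(y+\theta)$, \eqref{eq:sum1} and \eqref{eq:sum2} bound the derivatives of all iterates of $\tilde s$ by one constant. Summing over those $j\ge0$ for which $\tilde s^j(t)$ is defined, we get
\[\int_Iy\,dt\le\int_{I_0}\sum_jy(\tilde s^j(t))\,(\tilde s^j)'(t)\,dt\le2|\tau|\cdot CL.\]
This proves \eqref{eq:area}.

As $y$ is nondecreasing and not identically zero, \eqref{eq:area} bounds $T$. So we may choose $T$ with $y(T)=\eta_1$. By \eqref{eq:theta}, $\dot y\le2C_n'(\theta_0+y^n)$ on $I$. Inserting this in \eqref{eq:area} finishes the proof.
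\end{proof}

\subsection{Minimal sets}
\begin{proposition}\label{prop:min}
Every minimal subset of $\Sing$ is a closed orbit.
\end{proposition}
The proof takes up this subsection. Suppose that $M\subset\Sing$ is minimal and is not a closed orbit. Then every point of $M$ is recurrent and none is periodic. Let $\nu$ be an invariant probability measure on $M$. By \eqref{eq:b} and minimality, $b$ has a constant value $\mu$ on $\pi M$.

We use a small parameter $w>0$. We write $O(w^\infty)$ for a quantity that is $O(w^n)$ for every $n$, uniformly in the points involved.

\begin{lemma}\label{lem:flat}
In the chart of any $v\in M$, and for $|y|\le w$, the quantities $\Delta$, $\kappa-\mu$ and $G-e^{-\mu y}$ are $O(w^\infty)$.
\end{lemma}
\begin{proof}
Let $q\in C^\infty(\Sigma)$ vanish on $\pi M$, and suppose $dq\ne0$ at $\pi v$ for some $v\in M$. Near $\pi v$, the set $\{q=0\}$ is an arc, which must be $\{\pi f_tv\mid t\text{ small}\}$. Every $v'\in M$ near $v$ is tangent to this arc, so $v'=f_tv$ with $t$ small. As $v$ is recurrent, it is periodic, a contradiction. Thus $dq=0$ on $\pi M$. Applying this to the derivatives of $q$ along smooth vector fields, we see by induction that $q$ vanishes to infinite order on $\pi M$.

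This applies to $b-\mu$. Then $K+\mu^2=K_b=0$ on $M$, so it applies to $K+\mu^2$ too. Hence $K_b(\psi_yf_tv)=O(w^\infty)$. The lemma follows from \eqref{eq:Delta} and $\partial_yG=-\kappa G$.
\end{proof}

For $u\in\sm$ and $\rho>0$ let
\[Q(u,\rho)=\{v\in M\mid u=R_\theta\psi_yf_tv\text{ for some }|t|,|y|\le w,\ |\theta|\le\rho\}.\]

\begin{lemma}[Nonconcentration]\label{lem:nc}
For each $n\ge3$ we have $\nu(Q(u,w^n))=O(w^{n-1})$, uniformly in $u$.
\end{lemma}
\begin{proof}
Constants here may depend on $n$. Let $v$ and $v'=f_\tau v$ lie in $Q=Q(u,w^n)$. On the ball of radius $3w$ about $\pi u$, let $\vartheta$ be the angle from $W_v$ to $W_{v'}$. By \eqref{eq:W} and Lemma \ref{lem:flat}, $|d\vartheta|\le|\mu||\vartheta|+O(w^\infty)$. Since $|\vartheta(\pi u)|\le2w^n$, we get $|\vartheta(\pi v')|\le Cw^n$. Hence, with $r=Cw$,
\[f_\tau v=R_{\theta_0}\psi_{y_0}f_tv,\qquad|t|,|y_0|\le r,\quad|\theta_0|\le r^n.\]
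If $(y_0,\theta_0)=(0,0)$, then $\tau=t$ because $v$ is not periodic. Otherwise Lemma \ref{lem:flat} lets us apply Proposition \ref{prop:return} to $f_tv$, which gives
\[|\tau-t|\ge c_n\int_r^{2r}\frac{y\,dy}{r^n+y^n}\ge cr^{2-n}.\]
So $|\tau|\le Cw$ or $|\tau|>cw^{2-n}$. Thus an orbit segment of length $cw^{2-n}$ spends time at most $Cw$ in $Q$. Integrate this with respect to the invariant measure $\nu$.
\end{proof}

\subsubsection{Smoothing}
We use the volume to regard functions and measures as distributions, with pairing $\langle\cdot,\cdot\rangle$. Fix an even $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$ and $\int\beta=1$, and put $\beta_r(x)=\beta(x/r)/r$. Define the measures
\[m_0=\int\beta_w(y)\,(\psi_y)_*\nu\,dy,\qquad m_1=\int\beta_w'(y)\,(\psi_y)_*\nu\,dy.\]
Then $m_0$ is a probability measure, $m_1$ has total variation $O(1/w)$, and integration by parts gives $m_1=Hm_0$.

Both are almost invariant under $F_\mu=X+\mu V$. Indeed, $d\psi_y(F)=\partial_t=G(X+\kappa V)$ at $\theta=0$ by \eqref{eq:XH}. For smooth $\varphi$ and $|y|\le w$, invariance of $\nu$ and Lemma \ref{lem:flat} therefore give
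\[0=\int F(\varphi\circ\psi_y)\,d\nu=e^{-\mu y}\int(F_\mu\varphi)\circ\psi_y\,d\nu+O(w^\infty)\|\varphi\|_{C^1}.\]
Hence
\begin{equation}\label{eq:inv}
\langle F_\mu\varphi,m_j\rangle=O(w^\infty)\|\varphi\|_{C^1}\qquad(j=0,1).
\end{equation}

For $a\in C_c^\infty(-1,1)$ let $T_a\varphi=\int a(\theta)\,\varphi\circ R_\theta\,d\theta$. These operators commute with each other and extend to distributions. The adjoint of $T_a$ is $T_{\check a}$, where $\check a(\theta)=a(-\theta)$. Since $\nu=\int\beta_w(t)(f_t)_*\nu\,dt$, the distribution $T_am_j$ is the smooth function
\begin{equation}\label{eq:kernel}
T_am_j(u)=\int_M\frac{\beta_w(t)\,\beta_w^{(j)}(y)\,a(-\theta)}{G(t,y)}\,d\nu(v).
\end{equation}
Here $(t,y,\theta)$ are the coordinates of $u$ in the chart of $v$ with $|t|,|y|\le\eta$, and the integrand is $0$ if there are none. Consequently
\begin{align}
\|T_am_j\|_{C^1}&\le Cw^{-4}\|a\|_{C^1},\label{eq:C1}\\
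|T_am_j(u)|&\le Cw^{-2-j}\|a\|_\infty\,\nu(Q(u,\rho))\quad\text{if }\operatorname{supp}a\subset[-\rho,\rho].\label{eq:C0}
\end{align}
Also, if $\xi$ is a distribution for which $T_a\xi$ is smooth, then
\begin{equation}\label{eq:adj}
\langle T_a\xi,m_j\rangle=\lim_{r\to0}\langle T_a\xi,T_{\beta_r}m_j\rangle=\lim_{r\to0}\langle\xi,T_{\beta_r}T_{\check a}m_j\rangle=\langle\xi,T_{\check a}m_j\rangle.
\end{equation}

\subsubsection{The crossing identity}
The next lemma trades the sideways derivative $H$ for the angular operator
\[\LL a=-\mu\,\big(a\tan(\theta/2)\big)'.\]

\begin{lemma}\label{lem:identity}
For even $a\in C_c^\infty(-1,1)$,
\[\langle T_am_1,m_1\rangle=\langle T_{\LL^2a}m_0,m_0\rangle+O(w^\infty)\|a\|_{C^2}.\]
\end{lemma}
\begin{proof}
It suffices to show for $j=0,1$ that
\begin{equation}\label{eq:first}
\langle T_am_1-T_{\LL a}m_0,\,m_j\rangle=O(w^\infty)\|a\|_{C^1}.
\end{equation}
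Indeed, $\LL a$ is even, so $\langle T_{\LL a}m_0,m_1\rangle=\langle T_{\LL a}m_1,m_0\rangle$ by \eqref{eq:adj}. We can thus apply \eqref{eq:first} to $a$ with $j=1$, and then to $\LL a$ with $j=0$.

Fix $n\ge3$ and $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$. Split $a=a_1+a_2$, where $a_1(\theta)=\chi(\theta/w^n)a(\theta)$. Since $\tan(\theta/2)=O(w^n)$ on the support of $a_1$, both $a_1$ and $\LL a_1$ are bounded by $C\|a\|_{C^1}$. By \eqref{eq:C0} and Lemma \ref{lem:nc}, $a_1$ contributes $O(w^{n-5})\|a\|_{C^1}$ to the left side of \eqref{eq:first}.

For $a_2$ we use $dR_\theta(X)=\cos\theta\,X-\sin\theta\,H$, which gives
\[dR_\theta(F_\mu)=\cos\theta\,F_\mu-\sin\theta\,H+\mu(1-\cos\theta)V.\]
Integrate this against $g=a_2/\sin\theta$, which is smooth with $\|g\|_{C^1}\le Cw^{-2n}\|a\|_{C^1}$. Since $g\cdot(1-\cos\theta)=a_2\tan(\theta/2)$, integration by parts in the last term yields the exact identity
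\[T_{a_2}H-T_{\LL a_2}=T_{g\cos}F_\mu-F_\mu T_g.\]
Apply it to $m_0$. Three of the four terms are smooth by \eqref{eq:kernel}, hence so is $T_{g\cos}F_\mu m_0$. By \eqref{eq:adj}, the contribution of $a_2$ to \eqref{eq:first} is therefore
\[-\langle F_\mu T_{\check g\cos}m_j,m_0\rangle-\langle F_\mu T_gm_0,m_j\rangle.\]
This is $O(w^\infty)\|a\|_{C^1}$ by \eqref{eq:inv} and \eqref{eq:C1}. Since $n$ was arbitrary, \eqref{eq:first} follows.
\end{proof}

\subsubsection{Comparison of angular scales}
\begin{proof}[Proof of Proposition \ref{prop:min}]
Let $N$ be a large integer, to be chosen at the end; implied constants in $O(\cdot)$ may depend on it. Put $\lambda=\log(1/w)$ and $J=[5\lambda,N\lambda]$. For $\sigma\in J$ let $\delta=e^{-\sigma}\in[w^N,w^5]$ and
\[U_\sigma=T_{\beta_\delta}m_0,\qquad P_\sigma=T_{\beta_\delta}m_1,\qquad E(\sigma)=\|U_\sigma\|_{L^2}^2.\]
The function $U_\sigma$ is nonnegative, has integral $1$, and vanishes outside the $2w$-neighborhood of $M$. If $w^{n+1}\le\delta\le w^n$, then \eqref{eq:C0} and Lemma \ref{lem:nc} give $U_\sigma=O(w^{-2}w^{-n-1}w^{n-1})=O(w^{-4})$. With the Cauchy--Schwarz inequality, this yields
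\begin{equation}\label{eq:Ebounds}
1/\operatorname{vol}(\sm)\le E(\sigma)=O(e^{4\lambda})\qquad\text{on }J.
\end{equation}

Let $a_\sigma=\beta_\delta*\beta_\delta$, that is, $a_\sigma(\theta)=e^\sigma(\beta*\beta)(e^\sigma\theta)$. Then $E(\sigma)=\langle T_{a_\sigma}m_0,m_0\rangle$ and $\|P_\sigma\|_{L^2}^2=\langle T_{a_\sigma}m_1,m_1\rangle$. Since $\partial_\sigma a_\sigma=(\theta a_\sigma)'$, the expansion $\tan(\theta/2)=\theta/2+O(\theta^3)$ gives $\|\LL^2a_\sigma-\frac{\mu^2}4\partial_\sigma^2a_\sigma\|_\infty=O(\delta)$. Also $\|a_\sigma\|_{C^2}=O(w^{-3N})$. So Lemma \ref{lem:identity} and \eqref{eq:C0} imply
\begin{equation}\label{eq:P}
\|P_\sigma\|_{L^2}^2=\frac{\mu^2}4E''(\sigma)+O(w).
\end{equation}

Next apply $H$, as written in \eqref{eq:XH}, to the integrand in \eqref{eq:kernel} for $U_\sigma$. On its support we have $|\theta|\le\delta$ and $\kappa=\mu+O(w^\infty)$. Using $\partial_y(1/G)=\kappa/G$, we obtain
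\[\frac{\beta_w(t)}G\Big(\beta_w'(y)\beta_\delta(\theta)+\mu\beta_w(y)\big(\beta_\delta(\theta)+\theta\beta_\delta'(\theta)\big)\Big)+O(w^{-3}).\]
The error term vanishes unless $v\in Q(u,w^5)$, a set of measure $O(w^4)$. Since $\beta_\delta+\theta\beta_\delta'=\partial_\sigma\beta_\delta$, it follows that $HU_\sigma-\mu\,\partial_\sigma U_\sigma=P_\sigma+O(w)$ uniformly on $\sm$. Equivalently,
\[\frac d{dy}U_{\sigma-\mu y}(\psi_yu)=P_{\sigma-\mu y}(\psi_yu)+O(w).\]
Let $\sigma\in J$ be at distance at least $|\mu|L$ from the ends of $J$, and let $2w<\eps_0$. By Lemma \ref{lem:escape}, $U_{\sigma-\mu y}(\psi_yu)=0$ for some $y\in[0,L]$. Hence
\[U_\sigma(u)\le\int_0^L|P_{\sigma-\mu y}(\psi_yu)|\,dy+O(w).\]
Square this and integrate over $u$. As $\psi_y$ preserves volume, \eqref{eq:P} gives
\[E(\sigma)\le\frac{L\mu^2}2\int_0^LE''(\sigma-\mu y)\,dy+O(w).\]
For small $w$ the error is at most $E(\sigma)/2$ by \eqref{eq:Ebounds}, so
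\begin{equation}\label{eq:delay}
E(\sigma)\le L\mu^2\int_0^LE''(\sigma-\mu y)\,dy.
\end{equation}
If $\mu=0$, this already contradicts \eqref{eq:Ebounds}.

Otherwise, \eqref{eq:delay} forces exponential growth. Fix $\zeta\in C_c^\infty(-\frac12,\frac32)$ with $\zeta\ge0$ and $\zeta=1$ on $[0,1]$. Choose $B\ge2|\mu|L$ with $B^2\ge5L^2\mu^2\|\zeta''\|_\infty$; it depends on neither $N$ nor $w$. Let $E_j=\int_{jB}^{(j+1)B}E$ for those integers $j$ for which this interval lies in $J$. Multiply \eqref{eq:delay} by $\zeta(\sigma/B-j)$ and integrate by parts twice. For every $j$ but the first and the last, this gives $E_j\le\frac15(E_{j-1}+E_j+E_{j+1})$, that is,
\[4E_j\le E_{j-1}+E_{j+1}.\]
So one neighbor of the middle term is at least twice that term. By induction, the terms keep at least doubling in that direction, for at least $(N-5)\lambda/(2B)-3$ steps. By \eqref{eq:Ebounds},
\[2^{(N-5)\lambda/(2B)}=O(e^{4\lambda})\qquad\text{as }\lambda\to\infty.\]
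This is false if $N$ is chosen with $(N-5)\log2>8B$.
\end{proof}

\subsection{Flat annuli}
\begin{definition}[Flat annulus]
A \emph{flat annulus} is an embedded annulus in $\sm$ of the form $\{\psi_yf_tv\mid t\in\R,\ 0\le y\le a\}$, where $v$ is periodic, $a>0$, and each curve $t\mapsto\psi_yf_tv$ parametrizes a singular orbit.
\end{definition}

\begin{theorem}[Singular set]\label{thm:main}
If \eqref{H} holds, then $\Sing$ is a disjoint union of finitely many closed orbits and finitely many flat annuli.
\end{theorem}
\begin{proof}
Let $v_0\in\Sing$ have period $\ell$. For $v$ near $v_0$ we can write $f_\tau v=R_{\theta_0}\psi_{y_0}v$, where $(\tau,y_0,\theta_0)\to(\ell,0,0)$ as $v\to v_0$. If $v$ is singular, then by \eqref{eq:cubic} we may take $n=2$ in Proposition \ref{prop:return}. The integral there tends to infinity as $(y_0,\theta_0)\to(0,0)$. So $(y_0,\theta_0)=(0,0)$, that is, $f_\tau v=v$, for all singular $v$ close enough to $v_0$.

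Thus the periodic points form an invariant subset of $\Sing$ that is open in $\Sing$. Every singular orbit accumulates on a minimal set, which is a closed orbit by Proposition \ref{prop:min}. Hence every singular orbit enters this open set and is itself closed.

For singular $v$ near $v_0$, the orbit of $v$ is a periodic solution along $v_0$. By Corollary \ref{cor:cone}(3), near the orbit of $v_0$ the set $\Sing$ therefore coincides with $\{\psi_yf_tv_0\mid t\in\R,\ y\in Y\}$, where $Y=\{y\mid\Delta(\cdot,y)\equiv0\}$ is a closed interval containing $0$, possibly $\{0\}$. By compactness, $\Sing$ has finitely many components. Each is a closed orbit, or a surface tangent to $H$ that is fibered by closed orbits over a compact $1$-manifold. By Lemma \ref{lem:escape} such a surface has boundary, so it is a flat annulus.
\end{proof}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item $\Reg$ is open, connected and of full Liouville measure.
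\item Under (H2) of \cite{HW}, every magnetic flat strip consists of lifts of closed magnetic geodesics, and up to deck transformations there are only finitely many maximal strips.
\item The magnetic flow is Anosov if and only if all its closed orbits are hyperbolic.
\item On a smooth closed surface with $K\le0$ and negative Euler characteristic, every complete geodesic contained in $\{K=0\}$ is closed, and the prime ones lie in finitely many free homotopy classes.
\end{enumerate}
\end{corollary}
\begin{proof}
Finitely many disjoint embedded circles and compact annuli do not separate a connected $3$-manifold, which gives (1). Flat strips consist of singular magnetic geodesics \cite[\S3.5]{HW}, which gives (2). A singular closed orbit is not hyperbolic, since its Jacobi equation is $\ddot y=0$. So if all closed orbits are hyperbolic, then $\Sing=\varnothing$. By compactness, the quadratic form $y\dot y$ on solutions of the Jacobi equation then increases strictly over a fixed time, so the flow is Anosov \cite{Woj,MRS}. The converse is clear, and (3) follows. For (4), take $b=0$, passing to the oriented double cover if necessary.
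\end{proof}

\section{Ergodic theory}\label{sec:erg}
\subsection{Stable and unstable curves}
\begin{lemma}\label{lem:curves}
For small $\eps>0$, the following hold along every $v\in\sm$ and for all $|p|,|q|\le\eps$.
\begin{enumerate}
\item For $T\ge1$ there is a unique solution on $[0,T]$ with $y(0)=p$ and $y(T)=q$. It depends continuously on $(p,q)$.
\item There is a unique solution on $[0,\infty)$ with $y(0)=p$. Its initial angle $\theta^s_v(p)$ is continuous in $(v,p)$ and is the uniform limit of the initial angles in (1) as $T\to\infty$. Likewise, $(-\infty,0]$ defines $\theta_v^u(p)$.
\item If $v\in\Reg$ and $p\ne0$, then $p\,(\theta^u_v(p)-\theta^s_v(p))>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary \ref{cor:cone}, the solutions in question have $|y|\le\eps$. If $|y|\le2\eps$ on an interval of length $1$, then $|\theta|\le C\eps$ there, by the mean value theorem and Gronwall's inequality for \eqref{eq:lin}. So any two of these solutions are so close that one of the two orbits is a solution along the other. Uniqueness in (1) and (2) now follows from the statements about zeros in Corollary \ref{cor:cone}. Continuity follows from uniqueness and compactness.

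For existence in (1), start at $(p,\theta_0)$ and stop at time $T$ or when $|y|=2\eps$, whichever comes first. In the latter case $\dot y\neq0$ by Lemma \ref{lem:cone}, so the final value of $y$ is continuous in $\theta_0$. It equals $\pm2\eps$ when $\theta_0=\pm C'\eps$ with $C'$ a large constant, so it takes the value $q$. Letting $T\to\infty$ gives the rest of (2). Finally, $p\,\theta^s_v(p)\le0\le p\,\theta_v^u(p)$. If both angles vanish for some $p\neq0$, there is a nonzero solution on $\R$, and $v$ is singular by Corollary \ref{cor:cone}(3).
\end{proof}

The \emph{stable} and \emph{unstable curves} $\WW^s(v)$ and $\WW^u(v)$ are the graphs of $\theta_v^s$ and $\theta_v^u$ in the section $t=0$ of the chart of $v$. For $x$ near $v$, we slide $\WW^s(x)$ and $\WW^u(x)$ along the flow into this section. The resulting arcs depend continuously on $x$, and by Corollary \ref{cor:cone}(2) they are graphs over the $y$-axis. So Lemma \ref{lem:curves}(3) and the intermediate value theorem give every $v\in\Reg$ a \emph{product neighborhood} $\NN\subset\Reg$: for all $x,x'\in\NN$, some orbit meets both $\WW^s(x)$ and $\WW^u(x')$.

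\begin{lemma}\label{lem:pesin}
An invariant probability measure $m$ with $m(\Reg)=1$ is hyperbolic. For $m$-almost every $x$, the curves $\WW^s(x)$ and $\WW^u(x)$ are arcs in the surfaces $W^s(x)$ and $W^u(x)$. Every intersection of surfaces $W^s(x)$ and $W^u(x')$ is transverse.
\end{lemma}
\begin{proof}
We may assume that $m$ is ergodic. Let $u(x)$ be the limit as $T\to\infty$ of $\dot y(0)/y(0)$, where $y\not\equiv0$ solves the Jacobi equation along $x$ with $y(-T)=0$. Then $u$ is bounded and nonnegative, and $Fu+u^2+K_b=0$. If $\int u\,dm=0$, then $K_b=0$ on almost every orbit, contrary to $m(\Reg)=1$. So there is a positive exponent $\int u\,dm$. Since volume is preserved, there is a negative one too.

For almost every $x$, a short piece of the arc in (D1) slides into $\WW^s(x)$ and covers a part $|p|<\rho(x)$ of it, where $\rho>0$ is measurable. By recurrence we may assume that $x$ is recurrent and that $\limsup_{t\to\infty}\rho(f_tx)>0$. For a solution starting on $\WW^s(x)$, $|y|$ decreases to a limit. If this limit were positive, then shifting by times $t_j\to\infty$ with $f_{t_j}x\to x$ would produce a nonzero solution on $\R$ along $x$, and $x$ would be singular. So $y\to0$, uniformly on $\WW^s(x)$ by Dini's theorem. At some time $t$, all these solutions thus have $|y(t)|<\rho(f_tx)$. This proves the claim for $\WW^s(x)$, and $\WW^u(x)$ is analogous.

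A tangency would give a nonzero solution of the Jacobi equation that tends to $0$ in both time directions. This is impossible because its square is convex.
\end{proof}

\subsection{Ergodicity and equilibrium states}
For a continuous function $\varphi$ and $\omega\in\R$ let
\[\varphi^\pm(x)=\lim_{T\to\pm\infty}\frac1T\int_0^Te^{-i\omega t}\varphi(f_tx)\,dt.\]
Off an invariant null set $Z$, both limits exist and equal the projection of $\varphi$ to the eigenspace of frequency $\omega$ for the Liouville measure. They satisfy $\varphi^\pm\circ f_t=e^{i\omega t}\varphi^\pm$. Moreover, $\varphi^+$ is constant on strong stable manifolds, and $\varphi^-$ on strong unstable ones. By (D2) and Lemma \ref{lem:pesin}, for almost every $x'$ and then almost every $x$,
\begin{equation}\label{eq:hopf}
\varphi^+=\varphi^-\quad\text{on }W^s(x)\cap W^u(x').
\end{equation}

\begin{theorem}[Ergodicity]\label{thm:erg}
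If \eqref{H} holds, then the Liouville measure is ergodic and has positive entropy.
\end{theorem}
\begin{proof}
Take $\omega=0$. In a product neighborhood, Lemma \ref{lem:pesin} and \eqref{eq:hopf} give $\varphi^+(x)=\varphi^-(x')$ for a suitable fixed $x'$ and almost every $x$. By Corollary \ref{cor:main}(1), $\varphi^+$ is therefore constant almost everywhere. The entropy is positive by (D3).
\end{proof}

\begin{theorem}[Equilibrium states]\label{thm:es}
Assume \eqref{H}, and let $\varphi$ be a H\"older potential. With at most one exception, each ergodic equilibrium state of $\varphi$ is carried by a singular closed orbit. If the pressure $P(\varphi)$ exceeds the average of $\varphi$ over each singular closed orbit, then $\varphi$ has a unique equilibrium state. This holds if $\max\varphi-\min\varphi<\htop$, and in particular for $\varphi=0$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:pesin}, all ergodic measures that give positive mass to one product neighborhood are homoclinically related. The Liouville measure is among them. So all ergodic measures on $\Reg$ are in its class, and by (D4) at most one is an equilibrium state. By Theorem \ref{thm:main}, every other ergodic measure is carried by a singular closed orbit and has entropy $0$. The remaining claims follow from (D5), the ergodic decomposition, the bound $P(\varphi)\ge\htop+\min\varphi$, and $\htop>0$.
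\end{proof}

\subsection{Mixing}
\begin{theorem}[Bernoulli property]\label{thm:mix}
If \eqref{H} holds and $b$ is identically zero or has no zeros, then the Liouville measure is Bernoulli.
\end{theorem}
\begin{proof}
By (D3), we may assume that $b$ has no zeros, and we must exclude an eigenfunction of frequency $\omega\ne0$. If $\Sing=\varnothing$, the flow is Anosov. A volume-preserving Anosov flow on a $3$-manifold is mixing unless it is a suspension over a torus \cite{Ano}. The latter is impossible because $\pi_1(\sm)$ is not solvable.

So let $\Sing\ne\varnothing$, and suppose such an eigenfunction exists. Choose $\varphi$ not orthogonal to it. By ergodicity, $|\varphi^\pm|$ is almost everywhere a positive constant. By Theorem \ref{thm:main} there is a singular $v$, of period $\ell$, such that $\psi_yv$ is regular for small $y>0$. We work in the chart of $v$, where \eqref{eq:ode} is $\ell$-periodic. By Corollary \ref{cor:cone}(3), the only solution on $\R$ with $y\ge0$ is zero. With Lemma \ref{lem:cone}, it follows that a solution starting on $\WW^s(v)$ with $y>0$ decreases strictly to $0$. Its orbit is not closed, hence regular. Applying \eqref{eq:theta} backward with $n=2$ and $t_0\to\infty$ gives $|\dot y|\le Cy^2$, so
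\begin{equation}\label{eq:div}
\int_0^\infty y\,dt=\infty.
\end{equation}
The same statements hold in backward time for $\WW^u(v)$.

\emph{Connecting orbits.} Choose $x'$ close to a point of $\WW^s(v)$ and $x$ close to a point of $\WW^u(v)$, both with small positive $y$, so that Lemma \ref{lem:pesin} and \eqref{eq:hopf} apply and $\varphi^+(x),\varphi^-(x')\neq0$. By uniqueness, a stable or unstable curve coincides near each of its points with the corresponding curve of that point, after sliding. So Lemma \ref{lem:curves}(3) shows that, in the section $t=0$, the graph $\WW^u(x')$ crosses $\WW^s(v)$ at an isolated point with $y=p_*>0$. Likewise, $\WW^s(x)$ crosses $\WW^u(v)$ at an isolated point with $y=q_*>0$.

Apply Lemma \ref{lem:curves}(1),(2) and the Poincar\'e--Miranda theorem on small rectangles about $(p_*,q_*)$. For all large $n$ we get a solution $(y_n,\theta_n)$ on $[0,n\ell]$ that starts on $\WW^u(x')$ and ends on $\WW^s(x)$, with $y_n(0)\to p_*$ and $y_n(n\ell)\to q_*$. By Corollary \ref{cor:cone}, $y_n>0$. Let $T_n$ be the length of this orbit segment. The functions $\varphi^-$ on $\WW^u(x')$ and $\varphi^+$ on $\WW^s(x)$ are continuous and nonzero, so \eqref{eq:hopf} shows that $e^{i\omega T_n}$ converges.

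\emph{Their lengths.} By \eqref{eq:ode}, $T_n=n\ell-\operatorname{sign}(b)A_n+Z_n$, where
\[A_n=\int_0^{n\ell}|1-G(t,y_n)|\,dt,\qquad Z_n=\int_0^{n\ell}G\,\Big(\frac1{\cos\theta_n}-1\Big)\,dt.\]
For fixed $T$, the solutions converge on the first and on the last $T$ units of time. By Corollary \ref{cor:cone}(1), the remaining part contributes at most $C(y_n(T)+y_n(n\ell-T))$ to $Z_n$, and the limit of this bound is small for large $T$. So $Z_n$ converges.

As $b\ne0$ and $\eps$ is small, $|1-G|$ is increasing in $y\in[0,\eps]$ and comparable to $y$. Thus $A_n\to\infty$ by \eqref{eq:div} and Fatou's lemma. Moreover, for large $n$,
\[y_{n+1}(t)<y_n(t)\quad\text{and}\quad y_{n+1}(t+\ell)<y_n(t)\qquad\text{on }[0,n\ell].\]
Indeed, the first inequality holds at $t=n\ell$ and the second at $t=0$, by strict monotonicity of the limiting solutions. Equality never occurs, by Corollary \ref{cor:cone}(2), because the two orbits compared stay close for all negative time in the first case and for all positive time in the second. Using the first inequality on $[0,n\ell/2]$ and the second on $[n\ell/2,n\ell]$, we get
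\[A_{n+1}\le A_n+C\int_{n\ell/2}^{n\ell/2+\ell}y_{n+1}\,dt=A_n+o(1).\]
The last step holds because any limit of the solutions near their midpoints is a solution on $\R$ with $y\ge0$, hence zero.

Since $A_n\to\infty$, we conclude that $A_{n+1}-A_n\to0$ along a subsequence. Convergence of $e^{i\omega T_n}$ then forces $e^{i\omega\ell}=1$, so $e^{i\omega A_n}$ converges. But a sequence that tends to infinity with upward steps $o(1)$ is dense modulo $2\pi/|\omega|$. This is a contradiction.
\end{proof}

\section{Examples}\label{sec:ex}
Flat annuli occur; the following is a variant of the construction in \cite[\S5]{HW}. Take a once-punctured hyperbolic torus and write its cusp as $dy^2+c^2e^{2y}dt^2$, with $t\in\R/\mathbb Z$ and $y\le2$. Cut along $y=0$ and double. In the resulting neck, replace the warping function $ce^{|y|}$ by the multiple $G$ of $e^{|\cdot|}*\beta$ that agrees with it for $|y|\ge1$. Then $G''\ge G$ and $G''\not\equiv G$, so $K\le-1$, and \eqref{H} holds for $b=1$. The closed horocycles with $1\le y\le2$, suitably oriented, form a flat annulus.

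Recall that $\varphi$ is \emph{Bowen-bounded} if there are $C,\eps>0$ such that $|\int_0^T(\varphi(f_tv)-\varphi(f_tv'))\,dt|\le C$ whenever $d(f_tv,f_tv')<\eps$ on $[0,T]$. The proof of (2) below adapts an observation of Coud\`ene and Schapira \cite{CS} about orbits that cross a flat cylinder.

\begin{proposition}[Nonuniqueness]\label{prop:non}
Assume \eqref{H}.
\begin{enumerate}
\item If $b$ has no zeros, then every Lipschitz potential is Bowen-bounded.
\item If there is a flat annulus, then some smooth potential has uncountably many ergodic equilibrium states.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $d(f_tv,f_tv')<\eps$ on $[0,T]$, then the orbit of $v'$ is a solution along $v$ with $|y|,|\theta|,|s(t)-t|\le C\eps$. On each of the two intervals of Corollary \ref{cor:cone}(1) we have $\int|\theta|\,dt\le C\eps$. Integrating $\dot s-1=-b(f_tv)y+O(y^2+\theta^2)$ over each of them then gives $\int|y|\,dt\le C\eps$, if $\eps$ is small. Hence
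\[\Big|\int_{s(0)}^{s(T)}\varphi(f_sv')\,ds-\int_0^T\varphi(f_tv)\,dt\Big|\le C\int_0^T(|y|+|\theta|)\,dt\le C\eps.\]
Replacing the limits $s(0),s(T)$ by $0,T$ costs at most $C\eps$.

(2) Take $v$ in the interior of the annulus, and let $\NN_r=\{|y|,|\theta|\le r\}$ in its chart. Fix a small $a>0$ such that $\NN_a$ is an embedded solid torus on which $\Delta=0$, and let $r<a/4$. A regular orbit that meets $\NN_r$ has $\theta\ne0$ there. Since $\dot\theta=O(\theta^2)$, it crosses the whole range $|y|\le a$ while $\theta$ changes by a factor of at most $2$. It thus spends a fraction at most $Cr/a$ of this crossing in $\NN_r$. So for small $r$, every ergodic measure $m$ on $\Reg$ has $m(\NN_r)\le\frac12$.

Let $\Lambda>2\htop$, and let $\varphi$ be smooth and supported in $\NN_r$, with $0\le\varphi\le\Lambda$ and $\varphi=\Lambda$ on $\NN_{r/2}$. For an ergodic measure on $\Reg$, the sum of its entropy and its integral of $\varphi$ is at most $\htop+\Lambda/2<\Lambda$. For a singular closed orbit this sum is at most $\Lambda$, with equality for each of the orbits $(y,\theta)=(y_0,0)$ with $|y_0|\le r/2$. All of these therefore carry equilibrium states.
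\end{proof}

\end{document}
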